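\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\DD}{\mathbb D}
\newcommand{\YM}{\mathcal{YM}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\LA}{\langle}
\newcommand{\RA}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
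\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Generic finiteness of Yang-Mills connections]{Generic finiteness of non-instanton Yang-Mills connections in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a generic smooth metric on a closed oriented four-manifold, we prove that only finitely many $\SU(2)$ or $\SO(3)$ Yang-Mills connections below any given energy are neither instantons nor abelian. A sequence of solutions can therefore bubble only if it consists of instantons. This excludes all instanton-anti-instanton configurations, whatever the charges and the shape of the tree, and all configurations with a non-minimal component. For every compact structure group, we prove that the energy spectrum of a generic smooth metric is discrete.
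\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Throughout, $M$ is a closed, connected, oriented four-manifold, $G$ is a compact Lie group, and $P\to M$ is a principal $G$-bundle. A metric $g$ defines the energy
\[
\YM_g(A)=\frac12\int_M|F_A|^2\,dV_g,
\]
whose critical points are the Yang-Mills connections. Those with $F_A^+=0$ or $F_A^-=0$ are the instantons. They minimize the energy, but non-minimal solutions exist already on $S^4$ \cite{SSU}.

By Uhlenbeck's theorems \cite{U1,U2}, a sequence of solutions with bounded energy subconverges to a bubble tree. This consists of a Yang-Mills connection $A_\infty$ on $M$ and finitely many Yang-Mills connections on $S^4$. Waldron and Yin \cite{WY} ask for the converse.

\vspace{2mm}
\noindent{\bf Question.} Which bubble trees are limits of smooth Yang-Mills connections?
\vspace{2mm}

When all the components are instantons of the same duality, many trees are realized by the gluing theory of Taubes and Donaldson \cite{T1,DK}. Little is known about the other trees, which enter the Morse theory of $\YM$ as critical points at infinity \cite{T2}. Yin \cite{Y} derived balancing conditions from the Pohozaev identity; see also Gauvrit \cite{Ga}. Waldron and Yin obtained further conditions from the deformations of an unobstructed anti-self-dual limit. On the round $S^4$, they excluded the $\SU(2)$-trees in which one component is a self-dual instanton of unit charge and the others are anti-self-dual. These conditions involve the curvature of a bubble at the point where it is attached, and they are empty when it vanishes there.

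A related problem is whether the \emph{energy spectrum}, the set of critical values of $\YM_g$, is discrete. It is the subject of a preprint of Feehan \cite{F} and is recorded as open in \cite{WY}, where it is settled below $16\pi^2$ for the trivial $\SU(2)$-bundle over the round sphere.

We treat both problems for generic smooth metrics, with no restriction on the manifold, the charges or the tree.

\subsection{Statement of results}
A property holds for \emph{generic} $g$ if it holds on a residual subset of the space of smooth metrics, with the $C^\infty$ topology. We call a connection \emph{abelian} if the components of its curvature commute at every point. This is so for all reducible $\SU(2)$-connections.

\begin{thm}\label{thm:main}
Let $G=\SU(2)$ or $\SO(3)$, and let $g$ be generic. For each $E_0$, there are only finitely many gauge-equivalence classes of Yang-Mills $G$-connections on $(M,g)$ with energy at most $E_0$ which are neither instantons nor abelian.
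\end{thm}

The two exceptions are necessary, since instantons and abelian solutions generally move in families. The theorem reduces the Question to the classical gluing problem for instantons.

\begin{cor}\label{cor:bubbling}
Let $G$ and $g$ be as in Theorem \ref{thm:main}. Suppose that Yang-Mills connections $A_k$ on $P$ converge to a bubble tree with at least one non-flat bubble. Then $A_k$ is an instanton for all large $k$. In particular, $A_\infty$ and the bubbles are either all self-dual or all anti-self-dual.
\end{cor}

\begin{thm}\label{thm:discrete}
Let $G$ be any compact Lie group. For generic $g$, the functional $\YM_g$ on $P$ has only finitely many critical values below any given level.
\end{thm}

Theorem \ref{thm:main} can be compared with the generic metrics theorems of Freed-Uhlenbeck \cite{FU} and White \cite{W}. Those are transversality statements at a smooth solution. They would not prevent infinitely many nondegenerate solutions from accumulating at a bubble tree, and this is what has to be ruled out here. Our results do not apply to the round $S^4$; see \S\ref{sec:discussion}.

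\subsection{Outline of the argument}
The bubbles live on flat space, so perturbing $g$ does not make them any less degenerate. We therefore do not try to compute an obstruction. We study instead how the energy of a solution varies with the metric.

Let $A$ be Yang-Mills for $g$, and let $\mathcal H$ be the space of $\operatorname{ad}P$-valued 1-forms $a\in L^4$ with $D_Aa\in L^2$. A \emph{continuation} of $A$ consists of diffeomorphisms $\Psi_{g'}$ of $M$ and forms $a(g')\in\mathcal H$, depending smoothly on $g'$ near $g$, such that $\Psi_g=\mathrm{id}$, $a(g)=0$, and $A+a(g')$ is a weak Yang-Mills connection for $\Psi_{g'}^*g'$. Its \emph{energy function} is
\[
E(g')=\YM_{\Psi_{g'}^*g'}(A+a(g')).
\]

\begin{thm}\label{thm:pairs}
Let $G$ be compact and $g$ generic. Any infinite sequence of pairwise inequivalent Yang-Mills connections on $P$ with bounded energy has two terms which admit continuations with the same energy function.
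\end{thm}

Theorem \ref{thm:discrete} follows at once. To deduce Theorem \ref{thm:main}, we show in \S\ref{sec:main} that the energy function determines the adjoint connection, outside the two exceptional cases. The Hessian of $E$ is a pseudodifferential operator, and the connection can be recovered from its symbol.

For Theorem \ref{thm:pairs}, we reduce the equation near an arbitrary bubble tree to finitely many variables, among them the lengths $L_i$ of the necks (\S\ref{sec:cylinder}-\ref{sec:bubbling}). The reduced energy has an asymptotic expansion in $e^{-L_i}$ and $L_i$, which we do not expect to converge. For real-analytic metrics, however, it extends to complex $L_i$ and is determined by its expansion. Theorem \ref{thm:finite} is a finiteness theorem for functions of this kind. Its proof (\S\ref{sec:finite}) passes through the scales of a given sequence one at a time. At each scale, formal identities are shown to be exact by deforming $g$ to an analytic metric while finitely many functionals are held fixed.

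The use of quasianalyticity at a saddle is due to Ilyashenko \cite{I}; see Kaiser-Rolin-Speissegger \cite{KRS} for several variables without logarithmic terms. Our function class resembles the Gevrey classes of Tougeron used in \cite{vdDS}, and we rely on Khovanskii's method \cite{Kh}. The principle that generic smooth functions are as tame as analytic ones appears in Le Gal \cite{LG} and, for limit cycles, in \cite{HA}.

\section{Functions of the neck lengths}\label{sec:functions}

\subsection{Statement of results}
For $0<a\le\frac16$ and $R\ge1$, let
\[
\Omega=\Omega(a,R)=\{L\in\C:\ \re L>R,\ |\im L|<e^{a\re L}\}.
\]
For $L\in\Omega^r$ we write $\lambda_i=e^{-L_i}$.

\begin{defn}
Let $U$ be a ball in a complex Banach space, and let $f(p,L)$ be a Banach-valued holomorphic function on $U\times\Omega^r$. We say that $f$ has \emph{degree at most $N$} if, for all $p$, $L$ and $i$, the value $f(p,L+2\pi\sqrt{-1}\,m\,e_i)$ is a polynomial of degree at most $N$ in the integer $m$, on the range where it is defined. We call $f$ \emph{admissible} if $f=\sum_{N\ge0}f_N$, where $f_N$ has degree at most $N$ and
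\[
\sum_N\vartheta^N\sup|f_N|<\infty
\]
for some $\vartheta>1$. For fixed $\vartheta$, the infimum of these sums is a complete norm $\|f\|$.
\end{defn}

Sums and products of admissible functions are admissible. By Cauchy's estimate, all derivatives of $f$ are admissible on a common smaller domain.

Now let $\cX$ be a separable real Fr\'echet space which is a decreasing intersection of Banach spaces $\cX^m$. Let $\cX_0\subset\cX$ be a Banach space with continuous dense inclusion, and let $\cG\subset\cX$ be open. In the application, $\cX$ is the space of smooth symmetric 2-tensors and $\cX_0$ is a space of analytic ones. The case $\cX=0$ is allowed.

\begin{defn}\label{def:regular}
Let $U$ be open in a real Banach space. A function $f(g,p,L)$ on $\cG\times U\times(R,\infty)^r$ is \emph{regular} if the following hold at each point of $\cG\times U\times(R,\infty]^r$. Those $L_i$ which are finite at the point are counted among the parameters $p$.
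\begin{enumerate}
\item[(i)] There is an integer $\sigma\ge1$ such that, for each $n$, $f$ is near the point a $C^n$ function of $g\in\cX^{m(n)}$, $p$, $\mu_i=e^{-L_i/\sigma}$ and $L_i\mu_i$, up to and including $\mu=0$.
\item[(ii)] If the point has $g\in\cX_0$, then near it $f$ extends to an admissible function whose parameters are $g\in\cX_0\otimes\C$ and $p$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:finite}
Let $U$ be finite-dimensional. Let $\Phi(g,x)$, where $x=(p,L,\xi)$, be a finite system of polynomials in $L$ and $\xi\in\R^l$ with real-valued regular coefficients. Let $Q=\Pi\times[R',\infty)^r\times\R^l$, where $\Pi\subset U$ is a compact box and $R'>R$. The following hold for $g$ in a residual subset of $\cG$.

\vspace{2mm}
\noindent (a) The system $\Phi(g,\cdot)$ has finitely many isolated zeros in $Q$.

\vspace{2mm}
\noindent (b) Given infinitely many distinct zeros $x_k\in Q$, there are $k\ne k'$ and a smooth map $x(g',\theta)$, defined for $g'$ near $g$ and $0\le\theta\le1$, such that
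\[
\Phi(g',x(g',\theta))=0,\qquad x(g,0)=x_k,\qquad x(g,1)=x_{k'}.
\]
\end{thm}

The proof is given in \S\ref{sec:finite}.

\subsection{Expansions and implicit functions}

\begin{lemma}\label{lem:expansion}
Let $f$ be admissible, $\sigma\ge2/a$ an integer, and $I\subset\{1,\dots,r\}$. There are functions $f_{\alpha\beta}$, for $\alpha,\beta\in\N^I$ with $\beta\le\sigma\alpha$, admissible in the remaining variables, such that
\begin{gather*}
|f_{\alpha\beta}|\le C\big(Ce^R(|\alpha|+1)^\sigma\big)^{|\alpha|}\|f\|,\\
\Big|f-\sum_{|\alpha|<n}f_{\alpha\beta}\lambda^\alpha L^\beta\Big|\le\big(Ce^Rn^\sigma|L_I|^\sigma|\lambda_I|\big)^n\|f\|\qquad(n\ge1).
\end{gather*}
Here $C$ depends only on $a$, $\sigma$, $\vartheta$ and $r$.
\end{lemma}

\begin{proof}
Let $\rho_N=ce^{-R}(N+1)^{-\sigma}$, and suppose $0<|\lambda_i|\le\rho_N$ for $i\in I$. If $c$ is small, then $H_i=|\lambda_i|^{-a}\ge100(N+1)^2$. Interpolation gives $f_N=G_N(\lambda_I,L_I)$, where $G_N(\lambda,T)$ is holomorphic and is a polynomial of degree at most $N$ in each $T_i$.

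As a function of $T_i$, it is bounded by $\sup|f_N|$ at points spaced $2\pi$ apart on a vertical segment of length $2H_i$. Markov's inequality for polynomials bounds it by twice this on the segment. Bernstein's inequality then bounds it by $C\sup|f_N|$ for $|T_i|\le H_i^{1/2}$. Hence the coefficient of $T^\beta$ is at most $C\sup|f_N|\prod|\lambda_i|^{a\beta_i/2}$. It follows that $G_N$ extends across $\lambda_i=0$, that only monomials $\lambda^\alpha T^\beta$ with $\beta\le\sigma\alpha$ occur, and that their coefficients are at most $C\rho_N^{-|\alpha|}\sup|f_N|$.

The $n$-th remainder of $f_N$ is therefore at most $(C|L_I|^\sigma|\lambda_I|/\rho_N)^n\sup|f_N|$. Indeed, if $|L_I|^\sigma|\lambda_I|/\rho_N$ is small we sum a geometric series, and otherwise we bound $f_N$ and the truncated series separately. Now sum over $N$, using $(N+1)^{\sigma n}\le(Cn)^{\sigma n}\vartheta^{N/2}$.
\end{proof}

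Applying the lemma in one variable after another shows that a real admissible function is regular, since a remainder of high order in $\lambda_i$ is a $C^n$ function of $\mu_i$ alone.

By (i), a regular function has an asymptotic expansion in any set of the variables $L_i$. The expansion may be differentiated term by term, and its coefficients are regular. By (ii) and the density of $\cX_0$, only integer powers of the $\lambda_i$ occur.

\begin{lemma}\label{lem:implicit}
Let $f(g,p,w,L)$ be regular, with $w$ among the parameters. Suppose that $f=0$ and $\p_wf$ is invertible at a point with $L=\infty$. Then the implicit function $w(g,p,L)$ is regular near that point. Substituting it into a regular function gives a regular function.
\end{lemma}

\begin{proof}
Condition (i) follows from the usual implicit function theorem. For (ii), note that the norm $\|\cdot\|$ is submultiplicative. A convergent power series in $w$ with admissible coefficients thus defines an analytic map on the Banach space of admissible functions. By Lemma \ref{lem:expansion}, each $f_N$ converges uniformly as $\re L\to\infty$. Hence the norm of $f-f|_{L=\infty}$ on $\Omega(a,R)^r$ tends to zero as $R\to\infty$. The contraction which produces $w$ can therefore be carried out in this Banach space.
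\end{proof}

\section{The action on a cylinder}\label{sec:cylinder}

\subsection{Statement of results}
Let $a=\sum a_i\,dy^i$ be a $\mathfrak g$-valued 1-form on $\{e^{-L}\le|y|\le1\}\subset\R^4$. We encode it by the $\R^4\otimes\mathfrak g$-valued function
\[
v(t,\theta)=e^{-t}\big(a_i(e^{-t}\theta)\big)_{i=1}^4
\]
on $[0,L]\times S^3$. Let $D=(1+\Delta_{S^3})^{1/2}$, which has eigenvalues $1,2,3,\dots$. If the normal component of $a$ vanishes on both boundary spheres, then in the Euclidean metric
\begin{equation}\label{gaffney}
\int|da|^2+|d^*a|^2\,dy=\int|\p_tv|^2+|Dv|^2\,dt\,d\theta.
\end{equation}
Indeed, by Gaffney's formula the left side is $\int|\nabla a|^2+\|v(0)\|^2-\|v(L)\|^2$, and $\int|\nabla a|^2=\int|\p_tv+v|^2+|\nabla_\theta v|^2$. Since $\|a\|_{L^4}=\|v\|_{L^4}$, the quantity \eqref{gaffney} controls $\|a\|_{L^4}^2$ uniformly in $L\ge1$.

Let $\gamma$ be a metric on the unit ball with $\gamma(0)=\mathrm{Id}$ and $\|\gamma-\mathrm{Id}\|_{C^1}<\eps_1$. Put
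\[
\cS(v)=\int\tfrac12|\p_tv|^2+\tfrac12|Dv|^2+\mathcal P,\qquad\text{where}\quad\int\mathcal P=\YM_\gamma(a)-\frac12\int|da|^2dy.
\]
Under the boundary condition above, $\cS=\YM_\gamma(a)+\frac12\int|d^*a|^2dy$. The density $\mathcal P$ is a polynomial in $v$ and $\p v$ whose coefficients are analytic functions of $\theta$ and $\gamma(e^{-t}\theta)$. Its quadratic part has coefficients $O(|\gamma-\mathrm{Id}|)$, and its other terms are of the types $v^3$, $v^2\p v$ and $v^4$.

For small $\eps_1$, the functional $\cS$ is therefore uniformly convex on a ball in $H^1$ whose radius is independent of $L$. For small boundary data $b\in H^{1/2}(S^3)^2$ it has a unique critical point in that ball. Denote the critical value by $\cN(b,\gamma,L)$. Its Hessian in $b$ is uniformly positive.

\begin{prop}\label{prop:neck}
(a) Let $\gamma$ vary among the $C^1$ tensors which extend holomorphically to a fixed complex neighborhood of $0$. Then $\cN$ is admissible near each point $(b,\gamma,\infty)$.

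\vspace{2mm}
\noindent (b) For each $n$ there is $m$ such that $\cN$ is a $C^n$ function of $b$, $\gamma\in C^m$, $\mu=e^{-L/12}$ and $L\mu$, up to and including $\mu=0$.
\end{prop}

\subsection{Necks of complex length}
Let $\Gamma_j$ be the set of measurable complex symmetric tensors on the unit ball with $|\gamma-\mathrm{Id}|\le2\eps_1|y|$, whose restriction to $|y|<e^{-j}$ extends holomorphically, with the same bound, to the complex ball of that radius. Part (a) is contained in the next lemma.

\begin{lemma}\label{lem:complexneck}
For $\gamma\in\Gamma_j$ and small complex $b$, the function $\cN$ is admissible on $\Omega(\frac16,3j+3)$, with $\vartheta=\frac32$ and with norm bounded independently of $j$.
\end{lemma}

\begin{proof}
Let $\ell=\re L$. Join $0$ to $L$ by the piecewise linear path $t(s)$, with $\re t(s)=s$, which is horizontal on the first and last thirds of $[0,\ell]$. On the middle third, $|t'|\le Ce^{\ell/6}$. The Euler-Lagrange equation along this path has the form
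\begin{equation}\label{EL}
\p_tv=u,\qquad\p_t(u+f_1)=D^2v+f_0,
\end{equation}
with $f_1=\mathcal P_u$ and $f_0=\mathcal P_v-\operatorname{div}_\theta\mathcal P_{\nabla v}$. With the weight $\varpi(s)=e^{\min(s,\ell-s)/2}$, we use the norms
\begin{align*}
\|(v,u)\|&=\|\varpi v\|_{L^2_sH^1}+\|\varpi v\|_{L^\infty_sH^{1/2}}+\|\varpi u\|_{L^2_sL^2},\\
\|(f_0,f_1)\|&=\|\varpi t'f_0\|_{L^2_sH^{-1}}+\|\varpi t'f_1\|_{L^2_sL^2}.
\end{align*}

First regard $f_0$ and $f_1$ as given. The functions $y_\pm=Dv\pm(u+f_1)$ satisfy
\[
\p_ty_\pm=\pm Dy_\pm-Df_1\pm f_0.
\]
Solve for $y_-$ forward from $0$ and for $y_+$ backward from $L$. On the $n$-th eigenspace the propagator has modulus $e^{-n|s-s'|}$. With the weight it has norm at most $2/n$ on $L^2_s$, and at most $n^{-1/2}$ from $L^2_s$ to $L^\infty_s$. Correct the boundary values by a solution $e^{-tD}b'+e^{-(L-t)D}b''$; this requires inverting $1-e^{-2LD}$. We obtain the solution of \eqref{EL} as $\mathsf Hb+\mathsf G(f_0,f_1)$, where $\mathsf H$ and $\mathsf G$ are bounded uniformly in $L$.

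On $S^3$ we have $H^{1/2}\subset L^3$, $H^1\subset L^6$ and $L^{6/5}\subset H^{-1}$. On the middle third, the factor $t'$ is absorbed by $|\gamma-\mathrm{Id}|\le2\eps_1e^{-\ell/3}$ in the linear terms, and by a spare factor $\varpi^{-1}\le e^{-\ell/6}$ in the others. Hence $V=(v,u)\mapsto f(V)=(f_0,f_1)$ is a uniformly bounded cubic polynomial map, whose linear part has norm $O(\eps_1)$. For small $\eps_1$ and $b$, the equation
\[
V=\mathsf Hb+\zeta\,\mathsf Gf(V)
\]
is solved by contraction for all complex $|\zeta|\le2$. The action of this solution, with $\zeta\mathcal P$ in place of $\mathcal P$, is a bounded function $\sum\cN_N\zeta^N$. Thus $\cN=\sum\cN_N$ and $|\cN_N|\le C2^{-N}$.

It remains to bound the degree of $\cN_N$. It is a finite sum of multilinear expressions, each involving at most $N+1$ integrations in $t$. Compose $\mathsf H$ and $\mathsf G$ with a spectral projection of $D$ of finite rank. For $s>j+1$, replace the coefficients of $\mathcal P$ by Taylor polynomials in $e^{-t}$. On that part of the path every integrand is then a finite sum of terms $t^iL^{i'}e^{nt}c(e^{-L})$, where $n\in\mathbb Z$ and $c$ is rational. Each integration raises $i+i'$ by at most one, and integration over $[0,j+1]$ does not raise it. The approximate $\cN_N$ is therefore holomorphic and has degree at most $N+1$. The approximations converge pointwise and boundedly, so the same is true of $\cN_N$.
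\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:neck}b]
Let $\gamma^{(j)}$ equal $\gamma$ for $|y|\ge e^{-j}$, and the Taylor polynomial of $\gamma$ of degree $m-1$ for $|y|<e^{-j}$. It lies in $\Gamma_j$ for large $j$, locally uniformly in $\gamma\in C^m$. Put
\[
d_j=\cN(b,\gamma^{(j+1)},L)-\cN(b,\gamma^{(j)},L).
\]
Cauchy's estimate on the complex line through $\gamma^{(j)}$ and $\gamma^{(j+1)}$ shows that $d_j$ has admissible norm $O(e^{-(m-1)j})$ on $\Omega(\frac16,3j+6)$. The same bound holds for $|d_j|$ at every real $L\ge1$.

By Lemma \ref{lem:expansion}, the coefficients of $d_j$ of order less than $n$ are $O(e^{(3n+1-m)j})$. Its $n$-th remainder is $O(e^{(3n+1-m)j}L^{12n}e^{-nL})$; for $L\le3j+6$ this follows from the bound on $|d_j|$. If $m>3n+1$ we may sum over $j$, and obtain
\[
\cN=\sum_{\alpha<n,\ \beta\le12\alpha}c_{\alpha\beta}(b,\gamma)e^{-\alpha L}L^\beta+O(L^{12n}e^{-nL}),
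\]
holomorphically in $b$ and $\gamma\in C^m$. The sum is a polynomial in $\mu$ and $L\mu$. Rescaling $[0,L]$ and using uniform convexity, we see that the first $m-1$ derivatives of $\cN$ in $L$ grow at most polynomially. By interpolation, the first $n$ derivatives of the remainder are $O(e^{-nL/2})$. The remainder is thus a $C^n$ function of $b$, $\gamma$ and $\mu$.
\end{proof}

\section{Bubbling analysis and proof of Theorem \ref{thm:pairs}}\label{sec:bubbling}

Realize $M$ as a real-analytic submanifold of some $\R^N$. Let $\cX^m$ be the space of $C^m$ symmetric 2-tensors on $M$. Let $\cX_0$ consist of the restrictions of the real, bounded holomorphic symmetric 2-tensors on a large ball in $\C^N$. Fix a countable analytic atlas which is closed under rational affine changes of coordinates.

\subsection{Charts}
A \emph{model} consists of the following data, which range over a countable set.
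\begin{itemize}
\item A finite tree with root $o$ and at least one edge, and a rational $\delta>0$.
\item For each child $v$ of $o$, a coordinate system from the atlas. We put $z_v=0$.
\item For each other vertex $v\ne o$, a rational point $z_v\in B_{1/2}\subset\R^4$.
\item For each vertex $w$, a bundle over $X_w$ trivialized along the boundary, and a connection $A_w^0$ on it from a fixed countable $C^\infty$-dense set.
\end{itemize}
Here $X_w$ is obtained from $M$ (if $w=o$) or from $\bar B_1$ (otherwise) by removing the balls $B_\delta(z_v)$, for $v$ a child of $w$. We require the corresponding balls $\bar B_{3\delta}(z_v)$ to be disjoint and interior.

Given $g$, points $\zeta_v$ near $z_v$, and large lengths $L_v$, we decompose $M$ as follows. Work in the coordinate system of the relevant branch, and put $\alpha_o=\mathrm{id}$ and $\varrho_o=1$. If $v$ has parent $w$, let
\[
c_v=\alpha_w(\zeta_v),\qquad\varrho_v=\delta\varrho_we^{-L_v},\qquad\alpha_v(y)=c_v+\varrho_v\,g(c_v)^{-1/2}y.
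\]
The neck of $v$ is parametrized by $\beta_v(y)=\alpha_v(e^{L_v}y)$, for $e^{-L_v}\le|y|\le1$. It carries the metric $\gamma_v=(\delta\varrho_w)^{-2}\beta_v^*g$, and $\gamma_v(0)=\mathrm{Id}$.

We consider only parameters for which $\|\gamma_v-\mathrm{Id}\|_{C^1}<\eps_1$ and the affine maps $y\mapsto\alpha_w^{-1}\beta_v((y-z_v)/\delta)$ are close to the identity at scale $\delta$. Interpolate between these maps on $B_{2\delta}(z_v)$ and the identity outside $B_{3\delta}(z_v)$, using a fixed cutoff, and then apply $\alpha_w$. This embeds $X_w$ in $M$, and these pieces together with the necks fill $M$. Let $g_w$ be the pullback of $\varrho_w^{-2}g$ to $X_w$. The metrics $g_w$ and $\gamma_v$ depend smoothly on $(g,\zeta,\lambda)$ up to $\lambda=0$, and analytically when $g\in\cX_0$.

Let $u=(u_w)$ be a collection of $H^1$ forms on the pieces $X_w$. Let $b_v(u)$ be the tangential boundary values of the connections $A_w^0+u_w$ at the two ends of the neck of $v$. When these are small, define
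\[
\cE(g,u,\zeta,L)=\sum_w\Big(\YM_{g_w}(A_w^0+u_w)+\tfrac12\|D_{A_w^0}^*u_w\|_{L^2}^2\Big)+\sum_{v\ne o}\cN(b_v(u),\gamma_v,L_v).
\]
The gauge-fixing terms are computed in fixed reference metrics. By Proposition \ref{prop:neck}, $\cE$ is regular. (At finite $L_v$, smoothness and analyticity follow from the implicit function theorem after rescaling $[0,L_v]$.)

The Hessian of $\cE$ in $u$ is Fredholm, also at $L=\infty$. Indeed, the Hessian of $\cN$ controls the tangential boundary values in $H^{1/2}$, so by Gaffney's inequality the Hessian of $\cE$ is coercive up to a compact term.

Let $(g_0,u_0,\zeta_0,\infty)$ be a zero of $\p_u\cE$, with $u_0$ small in $L^4$ as specified in the next proof. Write $u=u_0+q+q^\perp$, where $q$ lies in the kernel of the Hessian. Solve the complementary part of $\p_u\cE=0$ for $q^\perp$. By Lemma \ref{lem:implicit} this gives a regular function
\[
e(g,x),\qquad x=(q,\zeta,L),
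\]
and the zeros of $\p_qe$ correspond to the nearby zeros of $\p_u\cE$. We call this a \emph{chart}. By the Lindel\"of property, countably many charts cover all such points $(g_0,u_0,\zeta_0,\infty)$ in all models.

\begin{lemma}\label{lem:zeros}
A zero $x$ of $\p_qe(g,\cdot)$ defines a weak Yang-Mills connection on $(M,g)$ with energy $e(g,x)$, which is gauge equivalent to a smooth one. A smooth family of zeros $x(g')$ defines a continuation of it. For fixed $g$, the energy is constant along smooth paths of zeros.
\end{lemma}

\begin{proof}
Join the connections $A_w^0+u_w$ by the critical points of $\cS$. The result $A$ is piecewise $H^1$, with matching tangential traces, so it lies in $L^4$ and has $L^2$ curvature. It is critical for the sum of $\YM$ and the gauge-fixing terms. The allowed variations are of the same class, with zero normal component on the neck side of each interface.

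Let $\phi=D_{A_w^0}^*u_w$. Vary $A$ by $D_A\chi$, where $\chi$ is smooth on $X_w$ and zero on its boundary. Gauge invariance of $\YM$ and the identity $\LA\phi,[\phi,\chi]\RA=0$ give
\[
|\LA\phi,\Delta_{A_w^0}\chi\RA|\le C\|\phi\|_{L^2}\|u_w\|_{L^4}\|D_{A_w^0}\chi\|_{L^4}.
\]
By approximation we may take $\Delta_{A_w^0}\chi=\phi$, which yields $\|\phi\|^2\le C\|u_w\|_{L^4}\|\phi\|^2$. The constant is locally uniform in $A_w^0$, and the smallness we require is $C\|u_w\|_{L^4}<1$. Then $\phi=0$. On a neck, $d^*a$ has mean zero. The same argument, with Neumann conditions on $\chi$ and with \eqref{gaffney}, gives $d^*a=0$.

The normal component of a test form at an interface can be cut off at an arbitrarily small cost in $\mathcal H$. Thus $A$ is a weak Yang-Mills connection. Mollifying its local connection forms and applying \cite[Theorem 1.3]{U1}, we obtain local Coulomb gauges of class $H^1$. In these, $A$ is smooth \cite[Corollary 1.4]{U1}.

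The decompositions of $M$ for nearby parameters are related by smooth diffeomorphisms $\Psi$, which are affine near the interfaces and stretch the necks in their interiors. After pulling back by $\Psi$, the connections depend smoothly on the parameters in $\mathcal H$. This gives the continuation. Finally, the first variation of the energy of a Yang-Mills connection vanishes both for variations of the connection and for diffeomorphisms.
\end{proof}

\subsection{Bubbling sequences}

\begin{prop}\label{prop:cover}
Let $A_k$ be Yang-Mills connections for a smooth metric $g$, with bounded energy. After passing to a subsequence, they are represented by zeros $x_k$ of $\p_qe(g,\cdot)$ in one of the countably many charts, with $(q_k,\zeta_k)$ converging in the chart and $L_k\to\infty$.
\end{prop}

\begin{proof}
We use the standard bubble-tree convergence, ghost bubbles included, and the decay of curvature on necks; see \cite[Theorems 2.1 and 3.1]{WY} and \cite{Pa,Ra}. If there is no bubbling, we insert a flat bubble at an arbitrary point.

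Given $\eps>0$, enlarge the bubble scales by a fixed factor and take $\delta$ small. Choose the coordinate systems so that each concentration point is close to the origin and $g$ is close to $\mathrm{Id}$ there. We obtain a tree and parameters $\zeta_k\to\zeta_0$, $L_k\to\infty$ with two properties. The $A_k$ converge smoothly modulo gauge on a neighborhood of each $X_w$. On each neck, the curvature and its first derivatives are bounded in the cylindrical metric by $\eps(e^{-2t}+e^{-2(L-t)})$.

In a radial gauge \cite[Lemma 2.9]{WY}, the connection form $a$ on a neck obeys a similar bound. Apply Uhlenbeck's continuity method \cite[\S2]{U1} to the path $sa$, $0\le s\le1$. By \eqref{gaffney}, its constants are independent of $L$. We obtain a gauge in which $d^*a=0$, the normal component vanishes on the boundary, and $\|v\|_{H^1}\le C\eps$. In this gauge $v$ is the small critical point of $\cS$. By elliptic regularity it is bounded in $C^\infty$ near the two ends.

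After passing to a subsequence, these gauges converge along the boundary of $X_w$. We may therefore identify the bundles over $X_w$ with a fixed one, compatibly with the boundary trivializations, so that the $A_k$ converge smoothly. Choose $A_w^0$ close to the limit. The Dirichlet Laplacian is invertible, so gauge transformations equal to the identity on the boundary put $A_k$ in Coulomb gauge relative to $A_w^0$. The resulting $u_k$ are zeros of $\p_u\cE$. They converge to a small $u_0$, which is a zero at $L=\infty$ and so is covered by one of the charts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
Apply Theorem \ref{thm:finite} to $\Phi=\p_qe$, for each chart and each rational box. Let $g$ lie outside the countably many meagre sets which arise. By Proposition \ref{prop:cover}, a subsequence of the given connections is represented by distinct zeros $x_k$ in one box. Let $x(g',\theta)$ be as in Theorem \ref{thm:finite}b. By Lemma \ref{lem:zeros}, $x(g',0)$ and $x(g',1)$ define continuations of $A_k$ and $A_{k'}$, and their energies agree.
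\end{proof}

\section{Proof of Theorem \ref{thm:finite}}\label{sec:finite}

We argue by induction on $r$, and assume that part (a) is known for fewer than $r$ lengths.

\subsection{Counting components}\label{sub:components}
Let $S$ be a subset of the interior of $Q$, cut out by equations with independent differentials and by strict inequalities $q_j>0$. We include the inequalities which define that interior. Adjoining variables $\xi_j>0$ with $\xi_j^2q_j=1$ makes $S$ a closed submanifold of Euclidean space. For a residual set of points $b$, the squared distance to $b$ is a Morse function on $S$, with a minimum on each component. Its critical points, with their Lagrange multipliers, are nondegenerate zeros of a square system. So $S$ has finitely many components whenever such a system has finitely many nondegenerate zeros.

Suppose now that $\cX=0$ and that there are fewer than $r$ lengths. Call a function \emph{elementary} if it is built from regular functions and the coordinates by field operations and exponentials.

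\begin{lemma}\label{lem:khov}
A set $S$ as above which is defined by elementary functions has finitely many components. If $S$ is a curve, every elementary function on it is piecewise monotone, with finitely many pieces.
\end{lemma}

\begin{proof}
This is Khovanskii's argument \cite{Kh}. After adding variables and equations, there are no divisions and the only exponentials are $e^{\xi_1},\dots,e^{\xi_j}$. We show by induction on $j$ that square systems have finitely many nondegenerate zeros. The first assertion then follows from the paragraph above.

The case $j=0$ is part (a). In general, replace $e^{\xi_j}$ by a new variable $\xi'$. The nondegenerate zeros lie on the curve where the equations hold and their differentials are independent together with $d\xi'-\xi'd\xi_j$. By induction this curve has finitely many components. On each one, $\xi'e^{-\xi_j}$ is strictly monotone, so it equals $1$ at most once.

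For the second assertion, apply the first to the part of $S$ where the derivative of the function is nonzero.
\end{proof}

\subsection{Preparation}
Let $x_k\in Q$ be distinct zeros of $\Phi(g,\cdot)$. Fix a nonprincipal ultrafilter on the indices. Limits, orders of magnitude, and the phrase ``almost all $k$'' refer to it.

Replace each unbounded $\xi_j$ by $1/\xi_j$ and clear denominators. Then count all the $\xi_j$, and the bounded $L_i$, among the parameters $p$. We may also arrange the following.
\begin{equation}\label{independent}
\text{If $s_k\to\infty$, the finite nonzero limits $\lim L_i/s$ are linearly independent over $\Q$.}
\end{equation}
To see this, let $V$ be the ordered $\Q$-vector space spanned by the sequences $L_i$, modulo bounded sequences. Let $V_1$ consist of the elements which are $o(\max L_i)$, so that $V/V_1\subset\R$. Choose a positive basis of $V/V_1$ in which each nonzero image of an $L_i$ has strictly positive coordinates, and lift it to $V$. Subtracting a large element of $V_1$ from each lift makes the components of the $L_i$ in $V_1$ nonnegative. Repeat the procedure in $V_1$, and clear denominators.

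This gives a rational linear change of variables $L_i=\sum m_{ij}L'_j+l_i(p')$, with $m_{ij}\in\N$ and $p'$ bounded, such that the $L'_j$ tend to infinity and satisfy \eqref{independent}. The substitution preserves regularity. Condition (i) is clear. For (ii), it maps $\Omega(a/2,R'')^{r'}$ into $\Omega(a,R)^r$ for large $R''$, and it multiplies degrees by at most $r$. Only countably many changes of variables can occur.

From now on we use the coordinates $x=(p,u)\in\R^d$, where $u_i=1/L_i$, so that $x_k\to x_0$. Fix a countable set $\DD\subset\cX_0$ which is dense in $\cX$. Derivatives in $g$ are taken in directions from $\DD$.

For $J\subset\{1,\dots,r\}$, expand the regular coefficients of $\Phi$ in any set of lengths containing all those outside $J$. Let $\cO_J$ be the $\Q$-algebra generated by the resulting coefficients, their derivatives, the coordinates $x$, and the $1/u_j$ with $j\in J$. This is a countable ring of functions of $(g,x)$, defined for small $u_j>0$ $(j\in J)$, and closed under differentiation.

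Suppose that $h=(h_1,\dots,h_c)\subset\cO_J$, and that $\Delta$ is the Jacobian determinant of $h$ with respect to $c$ of the coordinates $x$. Then
\begin{equation}\label{Y}
Y=\{(g,x):\ h=0,\ \Delta\ne0\}
\end{equation}
is locally a graph over a convex open set of $g$ and the other coordinates. On such a graph, each $f\in\cO_J$ is continuous, and is analytic on the dense part where $g\in\cX_0$. This gives an \emph{identity principle}: if $f|_Y$ vanishes to infinite order at a point with $g\in\cX_0$, or vanishes on an open set, then it vanishes on that component of $Y$.

\subsection{Stages}
A \emph{scale} is a sequence $s=(s_k)$ with $s_k\ge1$. Given a scale, put $J=\{i:L_i=O(s)\}$ and
\[
\fp=\{f\in\cO_J:\ \text{for each $N$, }|f(g,x_k)|\le e^{-Ns_k}\text{ for almost all }k\}.
\]
All elements of $\cO_J$ are at most $e^{O(s)}$ along the sequence, so $\fp$ is a prime ideal.

Suppose that $h\subset\fp$ and $\Delta\notin\fp$ are as in \eqref{Y}. Newton's method in the $c$ chosen coordinates gives points $(g,y_k)\in Y$ with
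\begin{equation}\label{projection}
x_k=y_k+w_k,\qquad w_k\in\R^c,\qquad|w_k|\le e^{Cs_k}|h(g,x_k)|.
\end{equation}
We call $(s,h,\Delta)$ a \emph{stage} if it has the following two properties.

\vspace{2mm}
\noindent{\bf (V)} For almost all $k$, the whole ideal $\fp$ vanishes on the component of $Y$ through $(g,y_k)$.

\vspace{2mm}
\noindent{\bf (D)} Let a finite set $\cK\subset\cO_J$ and a neighborhood of $g$ be given. For almost all $k$ there is a smooth path $g_k(\theta)$ in that neighborhood, with $g_k(0)=g$, such that $(g_k(\theta),y_k)\in Y$ and each element of $\cK$ is constant along it. The endpoints $g_k(1)$ form a bounded set in a finite-dimensional subspace of $\cX_0$.
\vspace{2mm}

The following remark will be used to prove (D) once (V) is known. Enlarge $\cK$ to contain the coordinates. Choose a maximal subset $\cK_0\subset\cK$ such that $(h,\cK_0)$ has a full Jacobian minor $\Delta_\cK\notin\fp$, where directions from $\DD$ are allowed. On adding one more element of $\cK$, all full minors lie in $\fp$, so they vanish by (V). Consider a path in $Y$ starting at $(g,y_k)$ on which $\Delta_\cK\ne0$. Then
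\begin{equation}\label{dependence}
\text{if $\cK_0$ is constant along the path, so is all of $\cK$.}
\end{equation}

The next lemma is the only point at which genericity enters part (a).

\begin{lemma}\label{lem:first}
For $g$ in a residual set, which is independent of the sequence $x_k$, there is a stage with $s\equiv1$.
\end{lemma}

\begin{proof}
Here $J=\emptyset$, and $\fp$ consists of the functions vanishing at $(g,x_0)$. We impose two countable families of conditions on $g$, for $h\subset\cO_\emptyset$ and $f\in\cO_\emptyset$.

First, at any zero $(g,x)$ of $h$ where a given full Jacobian minor is nonzero, $\p_xh$ has full rank. The set of $g$ for which this fails is a countable union of closed sets. Its complement is dense by Sard's theorem, applied in the finitely many directions of $\DD$ which occur in the minor.

Second, if $f|_Y$ vanishes to infinite order at some $(g,x)\in Y$, then it vanishes near that point. To see that this is generic, cover $Y$ by countably many graphs over products of a convex open set and a compact box. Suppose that $f\not\equiv0$ on one of them. The set of $g$ over which it has a zero of infinite order is relatively closed. By the identity principle it misses $\cX_0$, so it is nowhere dense.

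Now choose $h\subset\fp$ with independent differentials at $(g,x_0)$, and with $c$ maximal. The first condition gives $c\le d$ and provides $\Delta$. By maximality, the derivatives along $Y$ of an element of $\fp$ lie in $\fp$, after multiplication by $\Delta$. So each element of $\fp$ vanishes to infinite order on $Y$ at $(g,x_0)$, and the second condition gives (V).

For (D), choose $g'\in\cX_0$ close to $g$, and start from the path $(g+\theta(g'-g),y_k)$. The implicit function theorem near $(g,x_0)$ corrects it, in the finitely many directions of $\Delta_\cK$, so that $h$ and $\cK_0$ are constant. Then apply \eqref{dependence}.
\end{proof}

Call a stage \emph{final} if $J=\{1,\dots,r\}$ and $h(g,x_k)=0$ for almost all $k$. If a stage is not final, define the next scale by
\[
s'_k=\min\Big\{-\log|h(g,x_k)|,\ \min_{i\notin J}L_i(x_k)\Big\}.
\]
Then $s'/s\to\infty$. Let $J'=J\sqcup I$ and $\fp'\subset\cO_{J'}$ be the associated index set and ideal.

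\begin{prop}\label{prop:step}
There is a stage $(s',h',\Delta')$ with $c'\le c$. If $I=\emptyset$, then $c'<c$.
\end{prop}

The proof occupies the next four subsections.

\subsection{The formal step}
Let $\K$ be the fraction field of $\cO_J/\fp$. By (V), its elements can be evaluated at $(g,y_k)$ for almost all $k$, and the nonzero ones have size $e^{o(s')}$. By \eqref{projection}, $L_i(y_k)=L_i(x_k)+o(1)$ for $i\in J'$. In particular, $u=\prod_{i\in J'}u_i$ is not in $\fp$. Put
\[
z=(w,\lambda),\qquad\lambda=\big(e^{-L_i(y)}\big)_{i\in I},
\]
so that $|z_k|\le e^{-s'_k+o(s'_k)}$.

Given $f\in\cO_{J'}$, expand it in the lengths $L_I$, and expand each term at $y+w$ in a Taylor series in $w$. The result is a power series in $z$ whose coefficients lie in $\cO_J[1/u]$ and are evaluated at $(g,y)$. Reducing modulo $\fp$ gives a homomorphism
\[
\cO_{J'}\to\K[[z]],\qquad f\mapsto\hat f,
\]
which commutes with $\p_w$.

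Let $\mathbb F$ be the field of sequences of size at most $e^{O(s')}$, modulo those smaller than every $e^{-Ns'}$. We complete it for the valuation $\operatorname{val}(a)=-\lim\log|a_k|/s'_k$. Evaluation at $(g,y_k,z_k)$ is a continuous homomorphism $\K[[z]]\to\mathbb F$, and it sends $\hat f$ to $f(g,x_k)$. Its kernel $\fq$ is prime, and $f\in\fp'$ if and only if $\hat f\in\fq$.

\begin{lemma}\label{lem:formal}
There are $h'=(h'_1,\dots,h'_{c'})\subset\fp'$, a Jacobian determinant $\Delta'\notin\fp'$ of $h'$ in the variables $w$, and $\delta\in\K[[z]]\setminus\fq$, such that
\[
\delta\hat f\in(\hat h')\qquad\text{for all }f\in\fp'.
\]
We have $c'\le c$, with strict inequality if $I=\emptyset$.
\end{lemma}

\begin{proof}
We first claim that if $\phi\in\fq$ and $\p_w\phi\subset\fq$, then $\p_\lambda\phi\subset\fq$. By \eqref{independent}, the numbers $\operatorname{val}\lambda_i$ are independent over $\Q$. Since the residue characteristic is zero, Kaplansky's theorem \cite{Ka} embeds $\mathbb F$ in a field of Hahn series $\mathbf k((T^\R))$, with $\K\subset\mathbf k$ and $\lambda_i=T^{\operatorname{val}\lambda_i}$. Each additive map $\chi:\R\to\Q$ defines a continuous $\mathbf k$-linear derivation $T^\gamma\mapsto\chi(\gamma)T^\gamma$. Applying it to the identity $\phi(w,\lambda)=0$ gives
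\[
\sum_i\chi(\operatorname{val}\lambda_i)\,\lambda_i\,\p_{\lambda_i}\phi=0
\]
in this field. The numbers $\chi(\operatorname{val}\lambda_i)$ are arbitrary, so the claim follows.

Let $\mathcal R=\K[[z]]_\fq$, a regular local ring. By the Jacobian criterion \cite[Theorem 30.10]{Ma}, the map $\phi\mapsto\p_z\phi\bmod\fq$ is injective on $\fq\mathcal R/\fq^2\mathcal R$. By the claim, so is $\phi\mapsto\p_w\phi\bmod\fq$.

Choose a maximal family $h'\subset\fp'$ whose $w$-gradients are independent modulo $\fp'$, and a minor $\Delta'\notin\fp'$. Then $\mathcal R/(\hat h')$ is regular. Bordering $\Delta'$ by $f$ and by one of the remaining variables $w_l$ defines derivations $f\mapsto X_lf$. They annihilate $h'$, and they preserve $\fp'$ by maximality. By the injectivity just proved, they span the tangent space of $\mathcal R/(\hat h')$. Hence they lower the order of any nonzero element of its maximal ideal, and the only proper ideal they preserve is zero.

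Thus the ideal of $\K[[z]]$ generated by the $\hat f$, for $f\in\fp'$, lies in $(\hat h')\mathcal R$. It is finitely generated, which gives $\delta$. If $I=\emptyset$, then $|h(g,x_k)|=e^{-s'_k}$, so $\fq$ is not the maximal ideal and $c'\le\dim\mathcal R<c$.
\end{proof}

\subsection{Division with bounds}
Fix a point $g^*\in\cG\cap\cX_0$, to be chosen later. By Definition \ref{def:regular}(ii), all elements of $\cO_{J'}$ extend holomorphically to a common domain near $(g^*,x_0)$. Call a complex point $(g,y)$ of this domain \emph{good} if $\fp$ vanishes there, and if $\re L_i(y)$ is large and $\im L_i(y)$ is bounded for $i\in J'$.

Consider functions $f(g,y,w)$ which are polynomials in $z$, in elements of $\cO_J$ evaluated at $y$, and in elements of $\cO_{J'}$ evaluated at $y+w$. Each has an expansion $\sum f_\alpha z^\alpha$. Let $\Theta\ge\max(2,1/|u(y)|)$. Lemma \ref{lem:expansion}, together with Cauchy's estimate on a polydisc $|w|\le\Theta^{-2}/C$, gives on that polydisc
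\begin{equation}\label{gevrey}
|f_\alpha|\le A_f\big(B_f(|\alpha|+1)^\sigma\big)^{|\alpha|},\qquad\Big|f-\sum_{|\alpha|<n}f_\alpha z^\alpha\Big|\le A_f(B_fn^\sigma|z|)^n.
\end{equation}
Here $A_f=C_f\Theta^{C_f}$ and $B_f=C'_f\Theta^{\sigma+2}$, and $\sigma$ is independent of $f$. If $I=\emptyset$, the expansion is an ordinary Taylor series. In that case the factors $(|\alpha|+1)^\sigma$, $n^\sigma$ and (below) $\nu^\sigma$ are omitted, and $C'_f$ is independent of $f$.

\begin{lemma}\label{lem:division}
Given such functions $f^1,\dots,f^q$, there are $\kappa\in\cO_J\setminus\fp$, independent of $g^*$, and a constant $C$ with the following property. Suppose that $\hat f\in(\hat f^1,\dots,\hat f^q)$. At a good point where $|\kappa|\ge1/\Theta$, for any $\nu\ge1$ with $(C'_f\Theta\nu^\sigma)^C|z|\le1$, we have
\[
|f|\le C_f\Theta^{C_f}(\nu^\sigma)^C\Big(\sum_l|f^l|+2^{-\nu}\Big).
\]
\end{lemma}

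\begin{proof}
Fix weights $\omega_i\in[1,2]$, independent over $\Q$, and order the monomials by $\omega\cdot\alpha$. By Dickson's lemma, the ideal contains finitely many series
\[
G_j=z^{\alpha_j}+(\text{terms of higher weight})
\]
such that the lowest monomial of each of its elements is divisible by some $z^{\alpha_j}$. Truncating the cofactors, we may take $G_j=\sum_lP_{jl}\hat f^l$ with $P_{jl}\in\K[z]$. Let $\kappa$ be a common denominator of the $P_{jl}$.

Hironaka's division algorithm gives $\hat f=\sum Q_jG_j$, where the series $z^{\alpha_j}Q_j$ have disjoint supports. Since the $G_j$ are monic, the $Q_j$ have coefficients in $(\cO_J/\fp)[1/\kappa u]$. The identity can therefore be evaluated at our point.

Let $\rho=(C'_f\Theta\nu^\sigma)^{-C_0}$, and put $\|\sum c_\alpha z^\alpha\|=\sum_{\omega\cdot\alpha<\nu}|c_\alpha|\rho^{\omega\cdot\alpha}$. The weights in $G_j-z^{\alpha_j}$ exceed $\omega\cdot\alpha_j$ by a fixed amount. So for a large $C_0$, independent of $f$, \eqref{gevrey} gives
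\[
\|G_j-z^{\alpha_j}\|\le\tfrac12\rho^{\omega\cdot\alpha_j},\qquad\|\hat f\|\le CA_f.
\]
It follows that $\sum\|z^{\alpha_j}Q_j\|\le2\|\hat f\|$. Cut off $\hat f$, $G_j$ and $z^{\alpha_j}Q_j$ at weight $\nu$, and evaluate at $|z|\le\rho^2/4$, where $|z^\alpha|\le(\rho/2)^{\omega\cdot\alpha}$. By these bounds and \eqref{gevrey}, $f$ differs from $\sum Q_jP_{jl}f^l$, with $Q_j$ truncated, by at most $C_f\Theta^{C_f}\rho^{-C}2^{-\nu}$. The lemma follows.
\end{proof}

We now fix the constants. If $I=\emptyset$, put $t_k=s'_k/3$. Otherwise fix $i_0\in I$ and let $t=L_{i_0}(y)/m$, where the integer $m$ is so large that $|z_k|\le e^{-2t_k}$. In both cases $t_k$ is comparable to $s'_k$.

Choose $C_1$ so that $\delta$ and $\Delta'$ have smaller valuation than $e^{-C_1t}$. Let $\delta^\flat$ be the truncation of $\delta$ below degree $n\ge C_1+3$, with denominators cleared. Choose $f^1,\dots,f^q\in\fp'$ whose series generate the same ideal as all the $\hat f$ with $f\in\fp'$. By Lemma \ref{lem:formal},
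\begin{equation}\label{selfimprove}
\delta^\flat\hat f^l\in\big(\hat h',\ z^\alpha\hat f^j:\ |\alpha|=n,\ 1\le j\le q\big).
\end{equation}
Let $\kappa$ serve in Lemma \ref{lem:division} for both of these ideals. Take $N$ large compared with $C_1$, and let $h^\flat$ and $\Delta^\flat$ be the truncations of the expansions of $h'$ and $\Delta'$ below degree $2N+2$. For a small $\eta>0$, to be chosen after $g^*$, consider the inequalities
\begin{equation}\label{star}
|z|\le e^{-\tau},\qquad|h^\flat|\le e^{-N\tau},\qquad e^{-\eta\tau}\le|\kappa|,|u|,|\Delta|,\qquad e^{-C_1\tau}\le|\delta^\flat|,|\Delta^\flat|.
\end{equation}
For any $\eta$ they hold at $(g,y_k,w_k)$ with $\tau=t_k$, and in each of them the ratio of the left side to the right side tends to zero.

Suppose that \eqref{star} holds at a good point, with $\tau$ large. Then $|h'|\le2e^{-N\tau}$ and $|\Delta'|\ge\frac12e^{-C_1\tau}$ at $y+w$. Newton's method in the variables of $\Delta'$ gives a unique nearby zero $\pi(g,y,w)$ of $h'$. It depends holomorphically on the point, and $|\delta^\flat|$ and $|\Delta'|$ remain at least $\frac14e^{-C_1\tau}$ there.

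\begin{lemma}\label{lem:small}
Let $f\in\fp'$, and suppose that \eqref{star} holds at a good point. If $I\ne\emptyset$, then
\[
|f\circ\pi|\le\exp(-e^{\eta\tau/2})\qquad\text{for }\tau\ge\tau_f.
\]
If $I=\emptyset$, then $f\circ\pi=0$ for $\tau\ge\tau_0$. Neither $\eta$ nor $\tau_0$ depends on $f$.
\end{lemma}

\begin{proof}
Take $\Theta=e^{\eta\tau}$. Take $\nu=e^{\eta\tau}$ if $I\ne\emptyset$, and let $\nu\to\infty$ otherwise. Apply Lemma \ref{lem:division} to \eqref{selfimprove} at the zero $\pi$ of $h'$. For small $\eta$ this gives
\[
e^{-C_1\tau}\sum|f^l|\le e^\tau\Big(e^{-n\tau}\sum|f^l|+2^{-\nu}\Big).
\]
The first term on the right can be absorbed. Now apply Lemma \ref{lem:division} to $f$ and $f^1,\dots,f^q$.
\end{proof}

\subsection{A complex curve}
Apply (D) to $\kappa$, $\Delta$, and the numerators of the coefficients of $h^\flat$, $\Delta^\flat$ and $\delta^\flat$. All the quantities in \eqref{star} are constant along the paths $(g_k(\theta),y_k,w_k)$. The endpoints $g_k(1)$ lie in a finite-dimensional space $V\subset\cX_0$. We let $g^*$ be their limit, and then fix $\eta$.

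Let $Z$ be the complex manifold of points $(g,y,w)$, with $g\in V\otimes\C$, at which $h(g,y)=0$ and $\kappa u\Delta\delta^\flat\Delta^\flat\ne0$. Suppose that $I\ne\emptyset$. Put $a_i=\lim L_i/t$ for $i\in J'$, so that $a_i=0$ for $i\in J$. Let $\varphi$ be the vector of holomorphic functions on $Z$ consisting of
\[
g-g^*,\qquad y-x_0,\qquad L_i/t-a_i,
\]
and the ratios $ze^t$, $h^\flat e^{Nt}$, $e^{-\eta t}/\kappa,\dots$ from \eqref{star}. Then $\varphi\to0$ along the endpoints. Fix a small $\eps>0$.

\begin{lemma}\label{lem:curve}
Almost all the endpoints lie in one component $S_0$ of the real part of $\{|\varphi|<\eps\}$. There is a curve $\gamma(t)$ in $S_0$, parametrized by the function $t\to\infty$, which for each $W$ extends holomorphically to a half-strip $\{\re t>T_W,\ |\im t|<W\}$. On this half-strip, $\varphi\to0$ as $\re t\to\infty$, and the $\im L_i$ are bounded.
\end{lemma}

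\begin{proof}
We work where $\re L_i>0$ and $\im L_i$ is bounded, for $i\in J'$. Regard the $\im L_i$ as parameters. The real and imaginary parts of all functions below are then elementary, with the $|J|<r$ lengths $\re L_j$, $j\in J$. So Lemma \ref{lem:khov} applies, and it gives $S_0$. Note that the conditions $|\varphi|\le\eps$ and $\re t\le T$ confine a point to a compact subset of $Z$.

{\bf Step 1.} We select the curve by Milnor's method \cite{Mi}. Use $g$, $w$, and the coordinates of $y$ not involved in $\Delta$ as local coordinates on $Z$. The function $\omega=\sum\varphi_j^2$ is positive on $S_0$, with infimum zero. Let $\psi$ be the sum of $t$ and a generic linear form in the coordinates. It attains a minimum on each small level set of $\omega$ in $S_0$. At a regular level, the minimum lies for some $l$ in the set
\[
\p_l\omega\ne0,\qquad H_j:=\p_l\omega\,\p_j\psi-\p_j\omega\,\p_l\psi=0\quad(j\ne l).
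\]
By Sard's theorem this is a curve, cut out transversally. By Lemma \ref{lem:khov}, it has a branch $\gamma$ in $S_0$ on which $\omega\to0$. Then $t\to\infty$ on $\gamma$, and eventually $\mathsf j=\det d(H,t)\ne0$. The functions $dL_i/dt$ are eventually monotone, so they tend to $a_i$. Let $\tilde\varphi$ consist of $\varphi$ and the functions $dL_i/dt-a_i$.

{\bf Step 2.} The set $\Sigma=\{H=0,\ \mathsf j\ne0\}\subset Z$ is a Riemann surface with local coordinate $t$. Its closure in $Z$ is an analytic curve. Each added point is an end of a component of the real curve $\{\mathsf j>0,\ d\mathsf j/dt\ne0\}\subset\Sigma$. So there are finitely many of them in our region, and none with $\re t\ge T$ if $T$ is large. Let $\Sigma'\subset\Sigma$ be given by
\[
|\tilde\varphi|<\eps',\qquad|\im(L_i-a_it)|<\eps',\qquad|\im t|<W,\qquad\re t>T.
\]
We take $\eps'<\eps$ to be a regular value of the functions involved. The closure of $\Sigma'$ in $\Sigma$ is proper over $\re t$. Its boundary lies on finitely many real curves to which Lemma \ref{lem:khov} applies. Hence $\tilde\varphi$ has only finitely many limit values on $\p\Sigma'$ as $\re t\to\infty$.

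Let $P_j$ be a nonzero polynomial vanishing at the limit values of $\tilde\varphi_j$. Then $P_j(\tilde\varphi_j)$ is bounded on $\Sigma'$ and tends to zero along the boundary. It therefore tends to zero on all of $\Sigma'$. To see this, apply the maximum principle to $P_j(\tilde\varphi_j)e^{-bt}\,t/(t+T')$, with $T'$ large and $b\searrow0$. Thus $\tilde\varphi$ has finitely many limit values on $\Sigma'$.

{\bf Step 3.} Lift the vertical line through a large real $t$ to $\Sigma$, starting at $\gamma(t)$. As long as the lift stays in $\Sigma'$, $\tilde\varphi$ is close to the finite set of limit values, and hence to $0$. By integration, $\im(L_i-a_it)$ is also close to $0$. So the lift stays in $\Sigma'$ until $|\im t|=W$. These lifts give the extension.
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}
Let $Y'$ and $y'_k$ be defined by $h'$ and $\Delta'$. The map $\pi$ is also defined along the paths $(g_k(\theta),y_k,w_k)$, since it requires only finitely many terms of the expansions. These paths join $(g,y'_k)$, within $Y'$, to the image under $\pi$ of the endpoint.

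We first prove (V). Suppose that $I=\emptyset$. By (V) for the previous stage, the points of $Y$ near the endpoint with $g\in\cX_0$ are good. By Lemma \ref{lem:small} and the identity principle, $\fp'$ vanishes on the component of $Y'$ in question, for almost all $k$.

Suppose that $I\ne\emptyset$, and take $W>2\pi/\eta$ in Lemma \ref{lem:curve}. Around each point $\gamma(t)$ of the complex curve, consider the ball of radius $e^{-C\re t}$ in the coordinates of the complexification of $Y\times\R^c$. Here $g$ ranges over all of $\cX_0\otimes\C$. For large $C$, \eqref{star} holds on this ball with $\tau=\re t$. Its points are good, by (V) for the previous stage and analytic continuation from $S_0$.

Let $f\in\fp'$. By Lemma \ref{lem:small} and Cauchy's estimate, every derivative of $f\circ\pi$ is $O(\exp(-e^{\eta\re t/3}))$ along $\gamma$. We now use Watson's form of the Phragm\'en-Lindel\"of principle: a holomorphic function on the half-strip which is $O(\exp(-e^{b\re t}))$, with $bW>\pi/2$, is identically zero. Thus $f\circ\pi$ vanishes to infinite order along $\gamma$. By the identity principle, $f$ vanishes on the component of $Y'$ containing $\pi(S_0)$. This component is independent of $f$, and contains $(g,y'_k)$ for almost all $k$. This proves (V).

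To prove (D), let $\cK\subset\cO_{J'}$ be finite, and choose $\cK_0$ and $\Delta_\cK$ as in \eqref{dependence}. Apply (D) for the previous stage to the coefficients of the expansions of $h'$, $\cK_0$, $\Delta'$ and $\Delta_\cK$, up to a high degree. Along $(g_k(\theta),y'_k)$ these functions then vary by at most $e^{-N's'}$, where $N'$ is as large as we wish. On the other hand, $|\Delta'|$ and $|\Delta_\cK|$ are at least $e^{-Cs'}$, with $C$ fixed.

Newton's method in the finitely many directions of $\Delta_\cK$ corrects the path by an exponentially small amount, so that $h'$ and $\cK_0$ become constant. It does not move the initial point. By \eqref{dependence}, all of $\cK$, including the coordinates, is constant on the corrected path. \qed

\subsection{Completion of the proof}
Start from Lemma \ref{lem:first} and apply Proposition \ref{prop:step} repeatedly. Each step enlarges $J$ or decreases $c$, and none increases $c$. So we reach a final stage. There $y_k=x_k$ and $\Phi\subset\fp$, and $\Phi$ vanishes on the component of $Y$ through $(g,x_k)$.

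At the final stage, $c<d$. Indeed, suppose that $c=d$ at the first stage. Then $|h(g,x_k)|$ is comparable to $|x_k-x_0|$, which is nonzero and at least $\max u_i$. The next scale is therefore $O(\log\min L_i)$, so $I=\emptyset$ and $c$ decreases.

It follows that almost all the $x_k$ are non-isolated zeros. This proves (a).

For (b), let $Y_g$ be the fiber of $Y$ over $g$, intersected with a small rational box around $x_0$. In the variables $(p,L)$ it is a set of the kind considered in \S\ref{sub:components}, and only countably many such families of sets can occur. Apply (a) to the corresponding Lagrange systems, with parameter $(g,b)$. By the Kuratowski-Ulam theorem, for generic $g$ these systems have finitely many nondegenerate zeros for a residual set of $b$. Hence, for generic $g$, each $Y_g$ has finitely many components.

Two of the points $x_k$ are thus joined by a smooth path in $Y_g$. Since $\Delta\ne0$ along it, the implicit function theorem extends it to a family of paths $x(g',\theta)$ in $Y$. These lie in a component on which $\Phi$ vanishes. \qed

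\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:bubbling}}\label{sec:main}

In this section $G=\SU(2)$ or $\SO(3)$. We regard $F^\pm$ as maps from $\Lambda^\pm$ to $\operatorname{ad}P$. Pairing in the Lie algebra defines
\[
T_A=\LA F^+,F^-\RA\in\Gamma(\Lambda^+\otimes\Lambda^-),\qquad Z_A=\LA\nabla_AF^+,F^-\RA\in\Omega^1(\Lambda^+\otimes\Lambda^-).
\]
As in Lemma \ref{lem:zeros}, every member of a continuation is gauge equivalent to a smooth connection. So a continuation may be regarded as based at any nearby metric.

\subsection{Variation of the metric}
Let $h$ be a variation of $g$. The variation $\dot*$ of the Hodge star interchanges $\Lambda^+$ and $\Lambda^-$. Put $m=\frac12\dot*|_{\Lambda^+}$, so that $\frac12\dot*|_{\Lambda^-}=-m^T$. Every $m:\Lambda^+\to\Lambda^-$ arises in this way. The energy function of a continuation satisfies
\begin{equation}\label{firstvar}
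E'(h)=-2\int\LA F^-,mF^+\RA.
\end{equation}
In particular, $E'$ determines $T_A$.

Differentiate the continuation in the direction $h$. Subtracting the contributions of $\Psi$ and of an infinitesimal gauge transformation, we obtain a solution $a$ of the linearized Yang-Mills equation for $h$, with $D_A^*a=0$. This is an elliptic system of order two, whose source is of order one in $h$. So $a$ is given by a pseudodifferential operator of order $-1$ applied to $h$, up to an element of the finite-dimensional kernel. A pseudodifferential operator with finite-dimensional range is smoothing, so the kernel does not affect the symbol computations below.

Let $\phi$ and $\psi$ be the corresponding variations of $F^+$ and $F^-$. Differentiating $*F^\pm=\pm F^\pm$ gives $\phi^-=mF^+$ and $\psi^+=m^TF^-$. Differentiating $D_AF^\pm=0$ shows that $D_A^*(\phi^+-\phi^-)$ and $D_A^*(\psi^+-\psi^-)$ are algebraic in $a$. Define
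\[
B_A=2\Delta_A^{-1}D_A^+D_A^*:\Omega^-(\operatorname{ad}P)\to\Omega^+(\operatorname{ad}P),
\]
where $\Delta_A^{-1}$ is a parametrix. This is the Beurling-type operator of Donaldson-Sullivan \cite{DS}. Modulo operators of order $-2$ in $h$,
\begin{equation}\label{beurling}
\phi^+=B_A(mF^+),\qquad\psi^-=B_A^*(m^TF^-).
\end{equation}

Let $b(\xi):\Lambda^-\to\Lambda^+$ be the principal symbol of $B_A$. Under the isomorphism $\Lambda^+\otimes\Lambda^-\cong\operatorname{Sym}^2_0\R^4$, it is a nonzero multiple of the trace-free part of $\xi\otimes\xi/|\xi|^2$. Fix a point, and a gauge in which the connection form vanishes there. At that point, the symbol $b_{-1}$ of order $-1$ of $B_A$ is the same as for the trivial connection. So the symbol of $m\mapsto B_A(mF^+)$ is
\begin{equation}\label{symbol}
(b+b_{-1})\,mF^+-\sqrt{-1}\sum_j(\p_{\xi_j}b)\,m\,\nabla_jF^++O(|\xi|^{-2}).
\end{equation}

\begin{lemma}\label{lem:invariants}
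If $A$ and $A'$ have continuations with the same energy function, then $T_A=T_{A'}$ and $Z_A=Z_{A'}$.
\end{lemma}

\begin{proof}
The first identity follows from \eqref{firstvar}. Differentiate \eqref{firstvar} and use \eqref{beurling}. Up to a local term determined by $T_A$ and a term of order $-2$,
\[
E''(h_1,h_2)=-2K_A(m_1,m_2)-2K_A(m_2,m_1),\qquad K_A(m_1,m_2)=\int\LA m_1^TF^-,B_A(m_2F^+)\RA.
\]
Put $W=Z_A-Z_{A'}$. By \eqref{symbol}, the operator $K_A-K_{A'}$ has order $-1$. Its principal symbol is $-\sqrt{-1}$ times the real bilinear form
\[
\sum_j(m_1)_{\dot\beta\beta}\,(m_2)_{\dot\alpha\alpha}\,(\p_{\xi_j}b)_{\beta\dot\alpha}\,(W_j)_{\alpha\dot\beta},
\]
where undotted indices refer to $\Lambda^+$ and dotted indices to $\Lambda^-$. The sum of this operator and its adjoint has order $-2$, so the bilinear form is symmetric. Equivalently,
\[
\sum_j\p_{\xi_j}b\wedge W_j=0\qquad\text{in }\Lambda^2(\operatorname{Sym}^2_0\R^4).
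\]
Choose an orthonormal basis $e_0=\xi,e_1,e_2,e_3$. Then $\p_{\xi_0}b=0$, and for $j\ge1$, $\p_{\xi_j}b$ is a nonzero multiple of the symmetric product $\xi\cdot e_j$. By Cartan's lemma, $W_1,W_2,W_3$ lie in the span of these three products. Thus, for each unit vector $e$, the quadratic form $W(e)$ is divisible by every linear form $\xi\perp e$. It must therefore vanish.
\end{proof}

\begin{lemma}\label{lem:rank}
Suppose that $A$ is neither an instanton nor abelian, and that it has a continuation. There are metrics $g'\in\cX_0$ arbitrarily close to $g$ for which $T$ is invertible on a dense open subset of $M$.
\end{lemma}

\begin{proof}
The hypotheses on $A$ persist for nearby metrics, and each of the conditions $\det F^\pm\not\equiv0$ is open in $g'$. For $g'\in\cX_0$ the connection is analytic in local Coulomb gauges. It therefore suffices to show that $\det F^+$ cannot vanish identically for an open set of $g'$; the argument for $F^-$ is the same. Suppose that it does, and base the continuation at an analytic metric in that set.

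If $F^+$ has maximal rank one, we argue as in \cite{FU}. Locally $F^+=n\otimes\omega$, with $|n|=1$ and $\omega\ne0$. The component of $D_AF^+=0$ orthogonal to $n$ reads $D_An\wedge\omega=0$. So $n$ is parallel, and $[F,n]=0$. By analyticity the connection is abelian, a contradiction.

So $F^+$ has rank two on an open set. There, let $\omega\in\Lambda^+$ span its kernel, and let $n$ be a unit normal to its image. The variation of $\det F^+$ vanishes, which means that $\LA\phi^+,\omega\otimes n\RA=0$ for all $h$. Since $\LA F^+,n\RA=0$ and $m$ is arbitrary, \eqref{symbol} gives
\[
\sum_j\p_{\xi_j}\big(b(\xi)^T\omega\big)\otimes\LA\nabla_jF^+,n\RA=0.
\]
The map $\xi\mapsto b(\xi)^T\omega$ is a multiple of the Hopf map for the complex structure defined by $\omega$. Its derivative vanishes on the complex line through $\xi$, and is injective on the orthogonal complement. As $\xi$ is arbitrary, $\LA\nabla F^+,n\RA=0$, and so $\LA F^+,\nabla n\RA=0$. Hence $n$ is parallel and $F^+$ takes values in $\R n$, contrary to its having rank two.
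\end{proof}

\subsection{Completion of the proofs}

\begin{prop}\label{prop:rigidity}
Suppose that $A$ and $A'$ have continuations with the same energy function, and that $A$ is neither an instanton nor abelian. Then their adjoint connections are isomorphic.
\end{prop}

\begin{proof}
First base both continuations at a metric $g'$ given by Lemma \ref{lem:rank}, and apply Lemma \ref{lem:invariants}. On a ball where $T$ is invertible, put $X=F'^+(F^+)^{-1}$. The equality $T_A=T_{A'}$ gives $X^TF'^-=F^-$. Consequently
\[
0=Z_{A'}-Z_A=\LA(\nabla X)F^+,F'^-\RA,
\]
and $X$ is parallel. It therefore intertwines the curvatures: $X[F^+,s]=[XF^+,Xs]$ for all $s$. Since $F^+$ is surjective, $X$ is an isomorphism of Lie algebras.

The connections are analytic, so $X$ continues along every path in $M$ as a parallel isomorphism with $XF^+=F'^+$. This equation determines $X$ on a dense set, so the continuation is single-valued.

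Now let $g'\to g$. The connections converge in $L^4$, so the isometries $X$ are bounded in $W^{1,4}$. A subsequence converges to a parallel isomorphism for the metric $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
There are countably many $G$-bundles over $M$. Let $g$ satisfy Theorem \ref{thm:pairs} for all of them. By the Chern-Weil formula, only finitely many carry connections of energy at most $E_0$. An $\SO(3)$-connection has at most $|H^1(M;\mathbb Z/2)|$ lifts to $\SU(2)$.

If the theorem failed, there would thus be an infinite sequence of solutions on one bundle, neither instantons nor abelian, with bounded energy and pairwise non-isomorphic adjoint connections. This contradicts Theorem \ref{thm:pairs} and Proposition \ref{prop:rigidity}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bubbling}]
For an abelian solution, the quadratic term in the Weitzenb\"ock formula vanishes. Moser iteration then gives $\sup|F_A|\le C\|F_A\|_{L^2}$. Together with Theorem \ref{thm:main}, this shows that the non-instanton terms of the sequence have uniformly bounded curvature. A non-flat bubble forces $\sup|F_{A_k}|\to\infty$, so there are only finitely many such terms. The remaining terms have the duality prescribed by the charge of $P$, and it passes to every component of the limit.
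\end{proof}

\section{Discussions}\label{sec:discussion}

We close with three questions which our method leaves open.

The first is the Question for a prescribed metric, above all for the round $S^4$. Our argument uses the fact that families of solutions persist when the metric is varied, and a special metric need not have this property. On the round sphere, instanton-anti-instanton trees of arbitrary charge are not excluded by the results here.

The second is the form of Theorem \ref{thm:main} for other groups. Theorem \ref{thm:pairs} holds for every $G$, but Proposition \ref{prop:rigidity} uses $\dim\mathfrak g=3$. Further exceptions are needed in higher rank, since the direct sum or tensor product of an instanton and an anti-instanton can bubble. It seems reasonable to expect generic finiteness for non-instanton solutions whose holonomy algebra is simple.

Finally, the proof is not effective. It would be interesting to know how the number of solutions in Theorem \ref{thm:main} grows with $E_0$, and whether a signed count of them can be computed within the framework of \cite{T2}.

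\end{document}
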